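\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\OO}{\widetilde{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Fully Dynamic Exact Distances in Minor-free Graphs\\ in Truly Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exact distances in a weighted minor-free digraph can be maintained under edge insertions and deletions in truly sublinear time per update and per query. For planar graphs this has been known since the work of Fakcharoenphol and Rao \emph{[FOCS 2001]}, which depends on the Monge property. For minor-free graphs, no bound polynomially better than recomputation was known. In place of the Monge property our deterministic oracle uses \emph{stabbing paths}, adapting the method that Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng \emph{[FOCS 2025]} developed for the diameter problem. For $n$-vertex $K_h$-minor-free digraphs with nonnegative real lengths, we obtain:
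\begin{enumerate}
\item A deterministic oracle with $\OO(n^{1-1/(3h-5)})$ worst-case update and query time.
\item A Las Vegas oracle with $\OO(n^{24/25})$ update and query time. Its exponent does not depend on $h$, and it works against an adaptive adversary.
\item An algorithm that finds the length of a shortest directed cycle in $\OO(n^{13/9})$ expected time.
\end{enumerate}
The algorithms use neither embeddings nor the graph minor structure theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

In a sparse graph that changes over time, a distance query can always be answered by running Dijkstra's algorithm on the current graph, which takes $\OO(n)$ time.\footnote{We write $\OO(\cdot)$ to suppress polylogarithmic factors. The integer $h\ge5$ is fixed, and hidden constants may depend on it.} A \emph{fully dynamic distance oracle} should do better. It should support edge insertions, edge deletions and exact distance queries, each in \emph{truly sublinear} time $O(n^{1-\eps})$ for a constant $\eps>0$.

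For planar digraphs, Fakcharoenphol and Rao~\cite{FR06} achieved $\OO(n^{2/3})$ time per operation; see~\cite{Kle05,KMNS17} for refinements and extensions. They cut the graph into pieces of size $r$ and keep, for each piece, the matrix of distances among its $O(\sqrt r)$ boundary vertices. These matrices can have $\Theta(n)$ entries in total, so the decomposition by itself saves nothing. The saving comes from the \emph{Monge property}, a consequence of the cyclic order of vertices around a face, which lets Dijkstra's algorithm skip almost all entries. Faster planar oracles exist when the updates are known in advance~\cite{DPW22} or, in undirected graphs, when approximation is allowed~\cite{FGPP24}. Exact online oracles need polynomial time per operation under the online matrix--vector (OMv) conjecture~\cite{AD16}.

Minor-free graphs have separators of the same size as planar graphs~\cite{AST90}, but they have no faces and no Monge property. Karczmarz and Zheng~\cite{KZ25} name this property among the planar tools that do not appear to extend beyond bounded genus. For static problems, bounded \emph{VC-dimension} has proved to be a good substitute for planarity. It gives subquadratic algorithms for diameter and subquadratic-size distance oracles~\cite{DHV22,LW24,KZ25,CCG25,Zhe26}. The dynamic results for minor-free digraphs closest to ours allow only deletions, and maintain reachability or approximate distances~\cite{Kar18,KZ25}. To our knowledge, the basic question has remained open.

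\begin{question}\label{q:main}
Do weighted minor-free graphs admit a fully dynamic exact distance oracle with truly sublinear update and query time?
\end{question}

\subsection{Main Results on Dynamic Distances}

We answer Question~\ref{q:main} positively, even for directed graphs.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex digraph with nonnegative real edge lengths that undergoes edge insertions and deletions, and is promised to be $K_h$-minor-free at all times. With $\OO(n^{4/3})$ preprocessing time and space, exact distance queries in $G$ can be supported with
\begin{itemize}
\item $\OO(n^{1-1/(3h-5)})$ worst-case update and query time, deterministically; or
\item $\OO(n^{24/25})$ worst-case update time and $\OO(n^{24/25})$ expected query time. The answers are always correct, and the bounds hold against an adaptive adversary.
\end{itemize}
\end{theorem}

A change of length is a deletion followed by an insertion. The first bound is the smaller one for $h\le9$. Table~\ref{tab} compares both with earlier work.

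\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{r|ll|l}
graph class & \multicolumn{2}{c|}{previous} & new\\ \hline
planar & $\OO(n^{2/3})$ & \cite{FR06,Kle05,KMNS17} & \\
$K_h$-minor-free, deterministic & $\OO(n)$ & recomputation & $\OO(n^{1-1/(3h-5)})$\\
$K_h$-minor-free, randomized & $\OO(n)$ & recomputation & $\OO(n^{24/25})$
\end{tabular}
\caption{Time per operation of fully dynamic exact distance oracles for weighted digraphs.}
\label{tab}
\end{table}

\subsection{Technical Overview}

We keep the outer scheme of~\cite{FR06}. What has to be replaced is its core: a piece has $b$ boundary vertices, and we must run Dijkstra's algorithm through its $b\times b$ distance matrix in $O(b^{2-\eps})$ time.

\paragraph{Component 1: Stabbing paths.}
Our starting point is the diameter algorithm of Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng~\cite{CCG25}, which builds on~\cite{CW89,DHV22}. They order the vertices along a \emph{stabbing path}, in which balls break into few intervals, and they compute with these intervals instead of with vertices. For their distance oracles, they shift the balls by the distances from a reference vertex.

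Shifted balls also occur inside Dijkstra's algorithm. If $i$ and $j$ have labels $x_i$ and $x_j$, then $j$ makes $i$ useless at exactly those vertices $u$ with
\[
\dist(j,u)-\dist(i,u)\le x_i-x_j .
\]
(This rearrangement is Fredman's trick~\cite{Fre76}, applied to minor-free graphs in~\cite{KZ25}.) These vertices form a ball around $j$ with reference vertex $i$. The labels affect only the radius, so a stabbing path for $i$ can be prepared before they are known. The low-diameter decompositions of~\cite{CCG25} are tied to unweighted graphs, and we do not use them.

\paragraph{Component 2: Lazy discovery of Delaunay edges.}
Subtracting one ball for each pair $(i,j)$ would be too slow. We wait until $i$ is found to be useless at some vertex, search the shortest path to that vertex for the point where it leaves the Voronoi cell of $i$, and subtract the ball of the cell entered there. The pairs found in this way form a minor-free graph, so there are only $O(b)$ of them. This gives the deterministic oracle.

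\paragraph{Component 3: Classes cut out by sampled cells.}
VC-dimension $d$ saves a factor of about $b^{1/d}$ in online Boolean matrix--vector products~\cite{ABM25}, and under the OMv conjecture it cannot save much more~\cite{AASW26}. To remove $h$ from the exponent, we use a sampling argument that resembles the one behind the stabbing paths of~\cite{CCG25}, where a random sample of the sets splits the vertices into classes that few of the other sets cross.

We sample Voronoi cells. We delete a tree inside each sampled cell and let the remaining connected components define the classes. A component that touches many cells must touch many sampled trees. Contracting components and trees gives a minor, so such components are rare. Here $h$ affects only constant factors, and we obtain the Voronoi partition of the $b$ boundary vertices in $\OO(b^{7/4})$ time.

\paragraph{Additional complications for online labels.}
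Component~3 needs all labels at once, whereas Dijkstra's algorithm reveals them one at a time. We work in phases. Before each phase, a polylogarithmic number of Voronoi diagrams yield short shared lists that contain the nearest unsettled vertices of every boundary vertex. The cost per piece becomes $\OO(b^{15/8})$.

\subsection{Shortest Cycles}

Running Dijkstra's algorithm from every vertex of a separator, and then recursing, finds a shortest directed cycle of a minor-free digraph in $\OO(n^{3/2})$ time. Our data structures speed up these searches.

\begin{theorem}\label{thm:cycle}
The length of a shortest directed cycle in an $n$-vertex $K_h$-minor-free digraph with nonnegative real lengths can be computed in $\OO(n^{3/2-1/(2h-2)})$ deterministic time, or in $\OO(n^{13/9})$ expected time.
\end{theorem}

\section{Preliminaries}

\subsection{Graphs and Divisions}

Digraphs have no loops and at most one edge per ordered pair. Minors, adjacency and connectivity refer to the underlying undirected graph. Lengths are only added, subtracted and compared. There is a constant $c=c(h)\ge1$ such that every simple $K_h$-minor-free graph on $k$ vertices has at most $ck$ edges~\cite{Mad67}.

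Given a partition of the edges into \emph{pieces}, a vertex is \emph{shared} if it lies in more than one piece.

\begin{lemma}\label{lem:div}
Let $G$ be $K_h$-minor-free with $m$ edges, let $T\subseteq V(G)$, and let $r\ge1$. In $\OO(m+|T|\sqrt r)$ deterministic time we can partition the edges into $O(1+m/r+|T|/\sqrt r)$ pieces, each having $O(r)$ edges and $O(\sqrt r)$ vertices that are shared or belong to $T$.
\end{lemma}

\begin{proof}
For $T=\varnothing$ this is Frederickson's $r$-division~\cite{Fre87}. We compute it with the deterministic linear-time algorithm of~\cite{BKLLM26} for balanced separators of size $O(\sqrt n)$, simulating vertex weights by pendant vertices.

For general $T$, attach a path with $\lceil\sqrt r\rceil$ edges to each $t\in T$, divide the resulting graph, and drop the paths. A piece containing $t$ either contains the whole path of $t$ or has a shared vertex on it. Each case occurs for $O(\sqrt r)$ vertices $t$ per piece.
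\end{proof}

We also need two standard consequences of sparsity (see, e.g.,~\cite{GHO17}).

\begin{lemma}\label{lem:sparse}
Let $\cX$ and $\cY$ be families of connected vertex sets in a $K_h$-minor-free graph, with all these sets pairwise disjoint.
\begin{enumerate}
\item[(a)] If each member of $\cY$ is adjacent to at least $2c$ members of $\cX$, then at most $2c|\cX|$ pairs in $\cX\times\cY$ are adjacent.
\item[(b)] If the members of $\cY$ have distinct neighborhoods in $\cX$, then $|\cY|=O(|\cX|+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), contract all the sets. The number $e$ of adjacent pairs satisfies $e\le c|\cX|+c|\cY|\le c|\cX|+e/2$.

For (b), start from the empty graph on $\cX$. Let each member of $\cY$ in turn add one missing edge between two of its neighbors, if there is one. The result is a minor, so at most $c|\cX|$ members add an edge. The neighborhood of every other member is a clique. The graph is $2c$-degenerate, so it has at most $4^c|\cX|+1$ cliques.
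\end{proof}

\subsection{Voronoi Diagrams and VC-dimension}

Let $H$ be a strongly connected $K_h$-minor-free digraph. A \emph{site} $i$ is a vertex of $H$ with an \emph{offset} $x_i$, which may be negative. We also write $i$ for the vertex. Fix a set of sites and a priority order on it. Site $j$ \emph{beats} site $i$ at $v$ if $x_j+\dist(j,v)<x_i+\dist(i,v)$, or if equality holds and $j$ has higher priority.

The best site at $v$ is the \emph{owner} of $v$, and the vertices owned by $i$ form the \emph{cell} of $i$. Two sites are adjacent in the \emph{Delaunay graph} if an edge joins their cells, or if the vertex of one lies in the cell of the other.

\begin{lemma}\label{lem:vor}
\begin{enumerate}
\item[(a)] If $j$ beats $i$ at $v$, and $v$ is on a shortest path from $i$ to $u$, then $j$ beats $i$ at $u$. Hence a cell contains every shortest path from its site to any of its vertices.
\item[(b)] The Delaunay graph is $K_h$-minor-free.
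\item[(c)] Suppose $i$ does not own $u$. On a shortest path from $i$ to $u$, take the first vertex not owned by $i$. Its owner is a Delaunay neighbor of $i$ and beats $i$ at $u$. In particular, the two best sites at any vertex are Delaunay neighbors.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\[
x_j+\dist(j,u)\le x_j+\dist(j,v)+\dist(v,u)\le x_i+\dist(i,v)+\dist(v,u)=x_i+\dist(i,u).
\]
If equality holds throughout, then $i$ and $j$ tie at $v$, so $j$ has higher priority.

(b) By (a), a nonempty cell is connected and contains the vertex of its site. The sites with nonempty cells therefore induce a minor of $H$. Every other site has degree one.

(c) The vertex in question is either $i$ itself or follows a vertex owned by $i$. This gives adjacency, and (a) shows that its owner beats $i$ at $u$. If $i$ is second best at $u$, that owner must be the best site at $u$.
\end{proof}

For a set $T$ of vertices, define the \emph{shifted ball} with reference vertex $i$, center $j$ and radius $\theta$ as
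\[
S_i(j,\theta)=\{u\in T:\dist(j,u)-\dist(i,u)\le\theta\}.
\]
A family of sets splits $T$ into \emph{classes}, two elements being in the same class if they belong to the same sets. The next proof is a version of the minor-building argument of~\cite{CEV07,BT15,LW24,KZ25}. The general bound of~\cite{KZ25} gives the exponent $h-1$. We gain one by making the reference vertex a site.

\begin{lemma}\label{lem:vc}
For fixed $i$, any $k\ge1$ shifted balls $S_i(j,\theta)$ split $T$ into $O(k^{h-2})$ classes.
\end{lemma}

\begin{proof}
By the Sauer--Shelah lemma, it is enough to show that no $h-1$ balls $S_a=S_i(j_a,\theta_a)$ realize all $2^{h-1}$ membership patterns. Suppose they do. Place a site $a$ at $j_a$ with offset $-\theta_a$, and a site of lowest priority at $i$ with offset $0$. Then $a$ beats $i$ at $u\in T$ exactly when $u\in S_a$.

At an element that lies only in $S_a$, the two best sites are $a$ and $i$. At an element that lies only in $S_a$ and $S_{a'}$, they are $a$ and $a'$. By Lemma~\ref{lem:vor}(c) the Delaunay graph is $K_h$, contradicting Lemma~\ref{lem:vor}(b).
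\end{proof}

\subsection{Stabbing Paths}

Given an ordering of a set $X$, the \emph{intervals} of $S\subseteq X$ are the maximal runs of consecutive elements of $S$. Chazelle and Welzl~\cite{CW89} proved that orderings as in the next lemma exist. The fast construction in~\cite{CCG25} is randomized and bounds the average number of intervals. Appendix~\ref{app:stab} modifies it to be deterministic and to bound the maximum.

\begin{lemma}\label{lem:stab}
Let $d\ge2$ be a constant. Suppose we are given $m$ subsets of a set $X$ of size $N$, any $k$ of which split $X$ into $O(k^d)$ classes. In $O(mN^{1+1/d})$ deterministic time we can order $X$ so that each of the $m$ sets has $\OO(N^{1-1/d})$ intervals.
\end{lemma}

\section{Framework for Dynamic Distances}\label{sec:frame}

The following problem isolates the work that Dijkstra's algorithm does in one piece.

\begin{problem}[Frontier structure]\label{prob:front}
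Let $H$ be a strongly connected $K_h$-minor-free digraph with $O(b^2)$ edges and a set $T$ of at most $b$ \emph{terminals}, where $b\ge2$. Preprocess $H$ in $\OO(b^3)$ deterministic time to support \emph{runs}. A run starts with all terminals unsettled and consists of the following operations.
\begin{itemize}
\item \textsc{Settle}$(i,x)$ settles an unsettled terminal $i$ with label $x_i=x$.
\item \textsc{Discard} may be called when the current top pair $(y,u)$ has $u$ settled. The caller promises that all later labels are at least $y$.
\end{itemize}
After each operation the structure reports a \emph{top pair} $(y,u)$, with $u\in T$, such that
\begin{enumerate}
\item[(F1)] $y=x_i+\dist(i,u)$ for some settled $i$, and
\item[(F2)] $y\le x_j+\dist(j,v)$ for all settled $j$ and unsettled $v\in T$.
\end{enumerate}
It may report nothing if all terminals are settled. The \emph{cost} of the structure is the total time of a run, including initialization.
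\end{problem}

Suppose we have a frontier structure of cost $\OO(b^{2-2\gamma})$, where $0<\gamma\le1/2$. Fix $1\le r\le n$. We first describe an oracle, modeled on~\cite{FR06}, that handles $O(n/r)$ updates.

\paragraph{Step 1: Division.}
Divide $G$ into $O(n/r)$ pieces by Lemma~\ref{lem:div}. The vertex set of a piece stays fixed, and its terminals are initially its shared vertices. Choose $b=\Theta(\sqrt r)$ so that each piece starts with at most $b/2$ terminals.

To make a piece strongly connected, add all missing reverse edges and join its components by two-way bridges. This creates no $K_h$ minor in the piece. The added edges have a symbolic length $\omega$ larger than every real number; formally, lengths are pairs compared lexicographically. Build a frontier structure for each piece. The total time is $\OO(n\sqrt r)$.

\paragraph{Step 2: Updates.}
Inserted edges are kept in a list of \emph{loose} edges. If an endpoint of an inserted edge is a nonterminal of a piece, which is then unique, it becomes a terminal of that piece. A deleted edge is removed from the list or from its piece. At most two pieces change, and we rebuild their structures in $\OO(r^{3/2})$ time. These pieces are subgraphs of the current graph, so they are $K_h$-minor-free.

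A piece with more than $b$ terminals is \emph{overloaded} and keeps no structure. It has gained $\Omega(\sqrt r)$ terminals, so the overloaded pieces have $O(n/\sqrt r)$ edges in total.

\paragraph{Step 3: Queries.}
For a query $(s,t)$, call a piece \emph{explicit} if it is overloaded or has $s$ or $t$ as a nonterminal. The \emph{search graph} consists of the loose edges, the edges of the explicit pieces and, for each other piece $H$, the complete digraph on its terminals with lengths $\dist_H$.

We keep a heap with the current top pair of each structure. Settling a vertex $v$ with label $x$ means calling \textsc{Settle}$(v,x)$ in each nonexplicit piece that has $v$ as a terminal, and inserting $(x+w,u)$ for each loose or explicit edge $vu$ of length $w$. First settle $s$ with label $0$. Then repeatedly examine the minimum pair $(y,u)$. If $u$ is unsettled, settle it with label $y$. Otherwise remove the pair, calling \textsc{Discard} if it came from a structure. When the heap is empty, return the label of $t$, or $\infty$ if $t$ has no label below $\omega$.

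\paragraph{Correctness.}
On an $s$--$t$ path in $G$, each maximal subpath inside a nonexplicit piece starts and ends at terminals. Conversely, a walk of length below $\omega$ in the search graph expands to a walk of the same length in $G$. So it suffices to show that the labels are the distances from $s$ in the search graph.

Assume this holds for the labels assigned so far. A shortest path to an unsettled vertex has an edge from a settled vertex to an unsettled one. By (F2), the minimum key $y$ is therefore at most the distance of every unsettled vertex. If $u$ is unsettled, (F1) shows that $y$ is its distance. The same inequality shows that all later labels are at least $y$, as \textsc{Discard} requires.

\paragraph{Time analysis.}
There are $O(r+n/\sqrt r)$ loose and explicit edges, and the structures take $\OO((n/r)\,r^{1-\gamma})$ time in total.

To allow arbitrarily many updates, we use global rebuilding. Every $\lceil n/r\rceil$ updates, start a new copy from a snapshot of the edge set, which is kept in a persistent search tree. Spread its construction over $\lceil n/r\rceil$ updates, let it replay the missed updates at double speed, and then switch to it. Only $O(1)$ copies exist at a time, each receives $O(n/r)$ updates, and the extra work is $\OO(r^{3/2})$ per update.

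\begin{lemma}\label{lem:frame}
A frontier structure of cost $\OO(b^{2-2\gamma})$ gives, for each $1\le r\le n$, a fully dynamic exact distance oracle with $\OO(n\sqrt r)$ preprocessing time and space, $\OO(r^{3/2})$ worst-case update time, and $\OO(r+n/r^\gamma)$ query time. If the cost is expected, so is the query time.
\end{lemma}

\paragraph{Organization.}
Section~\ref{sec:det} gives the deterministic frontier structure. Sections~\ref{sec:vor} and~\ref{sec:rand}, which can be read independently of it, give the randomized one. Section~\ref{sec:cycle} treats shortest cycles.

\section{A Deterministic Oracle from Stabbing Paths}\label{sec:det}

Let $H$, $T$ and $b$ be as in Problem~\ref{prob:front}. Put $d=h-2\ge3$ and $g=\lceil b^{1/d}\rceil$. Split $T$ arbitrarily into $O(b/g)$ \emph{groups} of at most $g$ terminals. From each terminal, compute all distances in $H$ and a shortest-path tree, with jump pointers for binary search along its paths. This takes $\OO(b^3)$ time.

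\paragraph{Stabbing paths.}
Fix a terminal $i$. For each $j$ in its group, the balls $S_i(j,\theta)$ form a chain as $\theta$ grows. Greedily choose at most $g+1$ of them so that every ball of the chain differs from a chosen one in at most $b/g$ elements. Apply Lemmas~\ref{lem:vc} and~\ref{lem:stab} to the $O(g^2)$ chosen balls to get an ordering $\lambda_i$ of $T$. This takes $O(g^3b)=O(b^2)$ time. Changing one element adds at most one interval, so \emph{every} ball $S_i(j,\theta)$ with $j$ in the group of $i$ has $\OO(b/g)$ intervals in $\lambda_i$.

For each such $j$, build a balanced tree over $\lambda_i$ whose nodes store the minimum and maximum of $\dist(j,u)-\dist(i,u)$. Given $\theta$, we list the intervals of $S_i(j,\theta)$ in $\OO(b/g)$ time by descending only through nodes that contain both members and nonmembers. We also build a range-minimum structure for $\dist(i,\cdot)$ over $\lambda_i$. The preprocessing for all $i$ takes $\OO(b^3)$ time.

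\paragraph{The algorithm.}
The settled terminals of each group are the sites of a separate Voronoi diagram, which we never construct. Their offsets are their labels, and terminals settled earlier have higher priority.

Each settled $i$ has a \emph{candidate set} $C_i\subseteq T$, stored in a search tree of disjoint $\lambda_i$-intervals. Each such interval $I$ is in a heap with key $x_i+\min_{u\in I}\dist(i,u)$, and ties are broken by the priority of $i$. The top pair consists of the smallest key $y$ and a terminal $u$ attaining it. Every pair consisting of a group and a terminal has a mark, initially unset.

\textsc{Settle}$(i,x)$ sets $C_i=T$, which is a single interval. For \textsc{Discard}, suppose the top pair $(y,u)$ comes from $C_i$. There are two cases.
\begin{enumerate}
\item If $u$ is unmarked for the group of $i$, mark it and remove $u$ from $C_i$.
\item Otherwise, find the first vertex on the tree path from $i$ to $u$ that $i$ does not own in the diagram of its group. Let $j$ be its owner. Remove from $C_i$ all terminals at which $j$ beats $i$.
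\end{enumerate}

\begin{lemma}\label{lem:lazy}
In Case~2 the required vertex exists, and $u$ is removed from $C_i$. Case~2 occurs $O(b)$ times in a run.
\end{lemma}

\begin{proof}
The mark was set when a pair $(y',u)$ from another terminal $i'$ of the group was discarded. If $i$ was already settled then, $u$ was in $C_i$, because candidate sets only shrink. In that case the heap order shows that $i'$ beats $i$ at $u$. If $i$ was settled later, then $x_i\ge y'$ and $i$ has lower priority, so again $i'$ beats $i$ at $u$. Thus $i$ does not own $u$. By Lemma~\ref{lem:vor}(c), $j$ exists and beats $i$ at $u$.

Afterwards $j$ beats $i$ nowhere in $C_i$, so the ordered pair $(i,j)$ does not occur again. Every vertex $v$ on the path satisfies $x_i+\dist(i,v)\le y$. Later sites have offsets at least $y$ and lower priority, so they do not beat $i$ at $v$. The owners along the path are therefore final, and $i$ and $j$ are adjacent in the Delaunay graph of their group at the \emph{end} of the run. By Lemma~\ref{lem:vor}(b), these graphs have at most $cb$ edges in total.
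\end{proof}

\paragraph{Correctness.}
Property (F1) is immediate. A terminal $v$ leaves $C_i$ only if $v$ is settled or another site of the group beats $i$ at $v$. So in each group that has a site, an unsettled $v$ lies in the candidate set of its owner. This gives (F2).

\paragraph{Time analysis.}
There are $O(b^2/g)$ marks, so initialization and Case~1 take $\OO(b^2/g)$ time.

In Case~2, the vertices owned by $i$ form a prefix of the path, by Lemma~\ref{lem:vor}(a). The owner of a vertex can be computed in $O(g)$ time, so binary search finds $j$ in $\OO(g)$ time. The terminals at which $j$ beats $i$ form a ball $S_i(j,\theta)$; this is also true for a strict inequality, since $T$ is finite. We subtract its $\OO(b/g)$ intervals from $C_i$. Each subtraction creates at most two intervals, and destroying an interval is charged to its creation. By Lemma~\ref{lem:lazy}, the cost is
\[
\OO\big(b^2/g+b\,(g+b/g)\big)=\OO(b^{2-1/d}).
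\]
Apply Lemma~\ref{lem:frame} with $\gamma=1/(2d)$ and $r=n^{2d/(3d+1)}\le n^{2/3}$. Since $3d+1=3h-5$, we obtain the first part of Theorem~\ref{thm:main}.

\begin{theorem}
Exact distances in a fully dynamic $K_h$-minor-free digraph can be maintained deterministically with $\OO(n^{1-1/(3h-5)})$ worst-case update and query time.
\end{theorem}

\section{Voronoi Diagrams from Sampled Cells}\label{sec:vor}

Again let $H$, $T$ and $b$ be as in Problem~\ref{prob:front}. A \emph{Voronoi query} specifies sites on distinct terminals, with arbitrary offsets, and asks for the owner of every terminal. Brute force takes $O(b^2)$ time.

\subsection{Preprocessing}

Store all distances and a shortest-path tree from each terminal. We use two divisions of $H$, which need not be nested.

\paragraph{Blocks and portals.}
Apply Lemma~\ref{lem:div} with the set $T$ and size parameter $b^{3/2}$, and call the resulting $O(b^{1/2})$ pieces \emph{blocks}. Let $B$ consist of the terminals and the vertices shared by blocks. We call its elements \emph{portals}. Each block has $O(b^{3/4})$ portals, so $|B|=O(b^{5/4})$. All edges incident to a component of $H-B$ lie in one block. Hence such a component is adjacent to $O(b^{3/4})$ portals.

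\paragraph{Tiles.}
Apply Lemma~\ref{lem:div} with the empty set and size parameter $b^{1/2}$, and call the resulting $O(b^{3/2})$ pieces \emph{tiles}. The \emph{rim} of a tile consists of its portals and the vertices it shares with other tiles. The rims have total size $O(b^{3/2}\cdot b^{1/4}+|B|)=O(b^{7/4})$.

As in separator-based sparsification~\cite{EGIS96}, we store a compressed version of each tile. Contract every component of the tile minus its rim, and among contracted vertices with equal neighborhoods keep only one. By Lemma~\ref{lem:sparse}(b) and sparsity, the compressed tiles have $O(b^{7/4})$ vertices and edges in total.

\subsection{Answering a Query}

For every site $i$, let $F_i$ be the vertex set of the union of the tree paths from $i$ to the portals that $i$ owns. By Lemma~\ref{lem:vor}(a), $F_i$ lies in the cell of $i$. The sets $F_i$ are thus disjoint, and each nonempty one is connected and contains $i$. They depend only on the query.

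Sample each site independently with probability $p=b^{-1/2}$. Let $R$ be the sample, and put $F=\bigcup_{i\in R}F_i$. Each vertex lies in $F$ with probability at most $p$.

\paragraph{Step 1: Finding the sampled trees.}
Skip this step if $R$ is empty. Otherwise, for each portal $v$, find the best site $i\in R$ at $v$. Then scan all sites in random order until one beats $i$ at $v$. If none does, $i$ owns $v$.

The probability that exactly $k$ sites beat $i$ at $v$ is at most $p$, and in that case the expected length of the scan is $O(b/(k+1))$. The expected time for all portals is therefore $O(|B|\,pb\log b)=\OO(b^{7/4})$.

We then list $F$ by walking up the stored trees from the portals owned by sampled sites, stopping at vertices already listed. This takes $O(pb^2)=O(b^{3/2})$ expected steps.

\paragraph{Step 2: Forming classes.}
For each component of $H-B-F$, the set of adjacent portals outside $F$ is a \emph{class}. Any two adjacent portals outside $F$ also form a class. These classes may overlap.

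Call a tile \emph{touched} if its rim meets $F$. An untouched tile is disjoint from $F$, because each nonempty $F_i$ is connected and contains a portal. Let $H'$ be the union of the touched tiles and the compressed versions of the untouched tiles. In expectation there are $O(pb^{7/4})$ touched tiles, each of size $O(b^{1/2})$. So $H'$ has expected size $O(b^{7/4})$.

The contracted sets avoid $B\cup F$, and each omitted vertex has a surviving twin. Hence the components of $H'-B-F$ correspond to distinct components of $H-B-F$, and they give the same classes up to repetition. A graph search in $H'$ lists these classes, whose total size is $O(|H'|)$.

\paragraph{Step 3: Growing the other cells.}
We find the owners of the portals outside $F$ by a Dijkstra-like process. To \emph{offer} site $i$ to portal $v$ is to give $v$ the key $x_i+\dist(i,v)$, with ties broken by the priority of $i$. Each portal keeps its best offer.

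Initially, offer each unsampled site to its own vertex, unless that vertex is in $F$. Then repeatedly take the unfinished portal $v$ with the best key, finish it, and declare the site $i$ of its offer to be its owner. For each class $K\ni v$ that has not yet received $i$, offer $i$ to all of $K$.

\paragraph{Correctness.}
Suppose all declarations so far are right, and let $v\notin F$ be an unfinished portal with true owner $j$. Then $j\notin R$. The tree path from $j$ to $v$ lies in the cell of $j$, so it avoids $F$. Consecutive portals on this path therefore share a class.

It follows that the first unfinished portal $w$ on the path has been offered $j$, with key at most $x_j+\dist(j,v)$. This offer is better than any offer to $v$ from another site. So the process neither stops while $v$ is unfinished nor finishes $v$ with a wrong owner.

\subsection{Time Analysis}

Let $t_K$ be the number of distinct owners of the portals in a class $K$. Step~3 takes $\OO(|B|+\sum_K t_K|K|)$ time. Set $L=Cp^{-1}\log b$ for a large constant $C$, and call $K$ \emph{heavy} if $t_K\ge L$.

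\begin{lemma}\label{lem:heavy}
With probability $1-O(b^{-3})$, we have $\sum_{K\text{ heavy}}t_K\le 4c|R|/p$.
\end{lemma}

\begin{proof}
Fix a vertex $v\notin B$. We explore its component in $H-B-F$, tossing the sampling coins only when they are needed. To \emph{inspect} a vertex $w$, first toss the coin of $i$ if $w\in F_i$ and that coin has not been tossed. We now know whether $w\in F$. If $w\notin B\cup F$, add $w$ to the component and schedule its neighbors for inspection. The exploration starts by inspecting $v$.

Pad the sequence of tosses with fresh coins. It is then a sequence of independent trials with success probability $p$. By a Chernoff bound, its first $e$ trials contain fewer than $pe/2$ successes with probability at most $\exp(-pe/8)$. Take a union bound over the $O(b^2)$ vertices $v$ and all $L\le e\le b$. With probability $1-O(b^{-3})$, every exploration that tosses $e\ge L$ coins sees at least $pe/2$ successes. Assume this happens.

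A heavy class $K$ has more than two portals, so it comes from a component $D$ of $H-B-F$. Explore from a vertex of $D$. Every portal of $K$ is inspected, and it lies in $F_i$ for its owner $i$. So at least $t_K$ coins are tossed. Each success exhibits a different set $F_i$, with $i\in R$, that is adjacent to $D$. Thus $D$ is adjacent to at least $pt_K/2\ge2c$ of these sets.

Apply Lemma~\ref{lem:sparse}(a), with $\cX$ the nonempty sampled sets $F_i$ and $\cY$ the components of the heavy classes. It gives $\sum_{K\text{ heavy}}pt_K/2\le2c|R|$.
\end{proof}

We split $\sum_K t_K|K|$ into three parts.
\begin{itemize}
\item Classes with at most $2c$ portals contribute $O(|H'|)$.
\item The larger classes come from disjoint components. They have total size at most $2c|B|$, by Lemma~\ref{lem:sparse}(a) with the portals as $\cX$. Those that are not heavy thus contribute $O(L|B|)=\OO(b^{7/4})$.
\item Every class has $O(b^{3/4})$ portals. By Lemma~\ref{lem:heavy}, the heavy classes contribute $O(b^{3/4}|R|/p)$, which has expectation $O(b^{7/4})$.
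\end{itemize}
The sum is always $O(b^3)$, so the failure event of Lemma~\ref{lem:heavy} adds only $O(1)$ to its expectation. Since all terminals are portals, we have proved the following.

\begin{theorem}\label{thm:vor}
After $\OO(b^3)$ deterministic preprocessing, a Las Vegas algorithm answers any Voronoi query in $\OO(b^{7/4})$ expected time.
\end{theorem}

\section{An Oracle with an Exponent Independent of \texorpdfstring{$h$}{h}}\label{sec:rand}

We turn Theorem~\ref{thm:vor}, applied to $H$ and to its reverse, into a frontier structure. Number the terminals and put $\delta(i,u)=\dist(i,u)+\eta\cdot\mathrm{index}(u)$, where $\eta$ is a symbolic infinitesimal that breaks ties. The next lemma is a substitute for the shallow cuttings of computational geometry~\cite{Mat92}. It is proved in Appendix~\ref{app:lists}.

\begin{lemma}\label{lem:lists}
Let $U\subseteq T$ and let $1\le\ell\le b$ be an integer. Using $\OO(1)$ Voronoi queries in $H$ and its reverse, and $\OO(b^2/\ell)$ further time, we can compute for every $i\in T$
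\begin{itemize}
\item a threshold $\theta_i$, which defines the set $Z_i=\{u\in U:\delta(i,u)\le\theta_i\}$, and
\item pointers to $O(\log b)$ disjoint lists whose union contains $Z_i$ and is contained in $U$.
\end{itemize}
With probability $1-O(b^{-3})$, simultaneously for all $i$, we have $|Z_i|\ge\min\{\ell,|U|\}$ and the lists of $i$ have total length $\OO(\ell)$.
\end{lemma}

\paragraph{The algorithm.}
Divide a run into phases of $\ell$ calls to \textsc{Settle}. At the start of a phase, let $U$ be the set of unsettled terminals. With one Voronoi query, compute $y_u=\min_i(x_i+\dist(i,u))$ for each $u\in U$, where $i$ ranges over the settled terminals. In the first phase, $y_u=\infty$. Put $U$ in a heap with these keys, and apply Lemma~\ref{lem:lists}.

For \textsc{Settle}$(i,x)$, remove $i$ from the heap and read $Z_i$ off the lists of $i$. If $|Z_i|<\min\{\ell,|U|\}$, replace $Z_i$ by $U$. Then set $y_u=\min\{y_u,\,x+\dist(i,u)\}$ for each unsettled $u\in Z_i$. If this is the $\ell$th call of the phase, start the next phase. The top pair is the minimum of the heap. Its terminal is unsettled, so \textsc{Discard} is never called.

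\paragraph{Correctness.}
Property (F1) is clear, and so is (F2) for terminals settled in earlier phases. Let $i$ be settled in the current phase. When a top pair is reported, fewer than $\ell$ elements of $U$ are settled. The set $Z_i$ either equals $U$ or contains the $\ell$ elements of $U$ nearest to $i$. Hence it contains a nearest unsettled terminal $u$, and $y_u\le x_i+\dist(i,u)$. This proves (F2) for every outcome of the random choices.

\paragraph{Time analysis.}
Each Voronoi query and each use of Lemma~\ref{lem:lists} draws fresh random bits after its input is fixed. The guarantee of the lemma holds for all $i$ at once, so the bounds hold even if the operations are chosen adaptively. A phase in which the guarantee fails costs $\OO(b^2)$ extra time, which is negligible in expectation. The expected cost is
\[
\OO\big((b/\ell)(b^{7/4}+b^2/\ell)+b\ell\big)=\OO(b^{15/8})\qquad\text{for }\ell=\lceil b^{7/8}\rceil .
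\]
Apply Lemma~\ref{lem:frame} with $\gamma=1/16$ and $r=n^{16/25}\le n^{2/3}$. No random choice is kept from one distance query to the next, so an adaptive adversary gains nothing. This completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}
Exact distances in a fully dynamic $K_h$-minor-free digraph can be maintained by a Las Vegas algorithm with $\OO(n^{24/25})$ worst-case update time and $\OO(n^{24/25})$ expected query time.
\end{theorem}

\section{Shortest Directed Cycles}\label{sec:cycle}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Find a balanced separator $S$ of size $O(\sqrt n)$~\cite{BKLLM26}. Apply Lemma~\ref{lem:div} with the set $S$, which gives $O(n/r)$ pieces. Take as terminals of a piece its shared vertices and its vertices in $S$. Build the frontier structures. Within each piece, also find the shortest cycle through each terminal by Dijkstra's algorithm. This takes $\OO(n\sqrt r)$ time.

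For each $s\in S$, the search of Section~\ref{sec:frame} finds the distances from $s$ to all terminals in $\OO(n/r^\gamma)$ time. A cycle through $s$ that is not contained in one piece returns to $s$ along a path inside some piece $H$, starting at a terminal $u\ne s$. So we minimize $\dist_G(s,u)+\dist_H(u,s)$ over the $O(n/\sqrt r)$ such pairs $(H,u)$. Each candidate below $\omega$ is the length of a nonempty closed walk, which contains a directed cycle that is no longer. Finally, we recurse on the components of $G-S$.

The top level takes $\OO(n\sqrt r+n^{3/2}/r^\gamma)$ time. For $r=n^{1/(1+2\gamma)}$ this is $\OO(n^{1+1/(2+4\gamma)})$, and the same bound holds for each of the $O(\log n)$ levels. Substituting $\gamma=1/(2h-4)$ and $\gamma=1/16$ gives the two bounds.
\end{proof}

\section{Conclusion and Open Questions}

Excluding a fixed minor is enough for fully dynamic exact distances in truly sublinear time, and the exponent need not depend on the minor. Our bounds are still well above the planar one, and several questions remain.
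\begin{itemize}
\item Is there a frontier structure of cost $b^{1+o(1)}$? The framework of Section~\ref{sec:frame} would then give $n^{3/4+o(1)}$ time per operation. Reaching $n^{2/3+o(1)}$ in this way would also require faster preprocessing.
\item Can an exponent independent of $h$ be achieved deterministically?
\item Do similar oracles exist for unit-disk graphs? They have bounded distance VC-dimension, but may be dense.
\end{itemize}

\appendix

\section{Deterministic Stabbing Paths}\label{app:stab}

As in~\cite{CCG25}, we form classes, order one representative of each class recursively, and keep the classes contiguous. The difference is that the sets defining the classes are chosen greedily.

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Let $C\ge1$ be such that any $k$ sets define at most $Ck^d$ classes. If $N<2C$, any ordering works. Otherwise put $k=\lfloor(N/2C)^{1/d}\rfloor$ and $\mu=(N\log_2N)/k$. The \emph{error} of a set $S$ with respect to a partition of $X$ is
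\[
\sum_K\min\{|K\cap S|,\ |K\setminus S|\},
\]
where $K$ ranges over the classes of the partition. Start with the single class $X$. While some given set has error above $\mu$, split all classes by that set.

Charge each split to the elements on its smaller side. An element is charged at most $\log_2N$ times, since the size of its class at least halves each time. Each iteration makes more than $\mu$ charges, so there are fewer than $k$ iterations. We end with at most $Ck^d\le N/2$ classes. Choose one representative per class, and order the representatives recursively to get $\lambda'$. Replace each representative by its class, in any order, to get $\lambda$.

Let $\mathrm{cr}_\lambda(S)$ count the consecutive pairs of $\lambda$ with exactly one element in $S$. Changing the membership of one element changes this count by at most $2$. Each given set $S$ differs in at most $\mu$ elements from a union $\tilde S$ of classes. Therefore
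\[
\mathrm{cr}_\lambda(S)\le\mathrm{cr}_\lambda(\tilde S)+2\mu=\mathrm{cr}_{\lambda'}(\tilde S)+2\mu\le\mathrm{cr}_{\lambda'}(S)+4\mu .
\]
The size of the ground set at least halves at each level, so $\mathrm{cr}_\lambda(S)=O(N^{1-1/d}\log N)$. Each iteration takes $O(mN)$ time, and summing over the levels gives $O(mN^{1+1/d})$.
\end{proof}

\section{Shared Lists of Nearest Terminals}\label{app:lists}

We prove Lemma~\ref{lem:lists}. The proof uses Clarkson--Shor sampling~\cite{CS89}, the postponement of troublesome elements to later rounds as in~\cite{Cha10}, and the recovery of isolated witnesses as in~\cite{Sei95}. ``With high probability'' means with probability $1-b^{-C}$ for as large a constant $C$ as we need.

\paragraph{Thresholds.}
If $|U|<4\ell$, take $\theta_i=\infty$ and the single list $U$. Otherwise draw $\Theta(\log b)$ independent samples, each of $\lceil|U|/(4\ell)\rceil$ uniform elements of $U$ with replacement. Let $\theta_i$ be the maximum, over the samples, of the least value of $\delta(i,\cdot)$ in the sample. This takes $\OO(b^2/\ell)$ time.

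One sample hits the $\ell$ elements nearest to $i$ with probability at most $1/2$. For $\sigma\le|U|$, it misses the $\sigma$ nearest with probability at most $\exp(-\sigma/(4\ell))$. So for some $\sigma=\Theta(\ell\log b)$ with $\sigma\ge2$, with high probability
\begin{equation}\label{eq:size}
\ell\le|Z_i|\le\sigma\qquad\text{for all } i\in T.
\end{equation}
We assume~\eqref{eq:size} when we bound the lengths of the lists. The other claims do not depend on it.

\paragraph{Probes.}
Each of the following operations takes one Voronoi query.
\begin{itemize}
\item A \emph{backward probe} takes $Q\subseteq U$ and returns, for every $i$, an element of $Z_i\cap Q$ if there is one. Use the sites $u\in Q$ with offsets $\eta\cdot\mathrm{index}(u)$ in the reverse of $H$. The owner of $i$ minimizes $\delta(i,\cdot)$ over $Q$.
\item A \emph{forward probe} takes $A\subseteq T$ and returns $\bigcup_{i\in A}Z_i$. Use the sites $i\in A$ with offsets $-\theta_i$ in $H$. An element $u\in U$ is in the union exactly when it is in $Z_i$ for its owner $i$.
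\end{itemize}

\paragraph{Counting pairs.}
Fix $X\subseteq U$, and let $Q$ contain each element of $X$ independently with probability $q$. Call a pair $\{u,v\}\subseteq X$ \emph{free} if some $Z_i$ contains $u$, $v$ and no other element of $Q$. Whether the pair is free is independent of whether $u$ and $v$ are sampled.

If a free pair lies in $Q$, then $u$ and $v$ are the two best sites at some terminal $i$ in the diagram of the backward probe for $Q$. By Lemma~\ref{lem:vor}(b) and (c), there are at most $c|Q|$ such pairs. Taking expectations and dividing by $q^2$ gives
\begin{equation}\label{eq:free}
\mathbb E[\text{number of free pairs}]\le c|X|/q .
\end{equation}

Let $\Gamma(u)$ be the set of $v\in X$ such that some $Z_i$ contains both $u$ and $v$. For $q=1/\sigma$, a pair contained in some $Z_i$ is free with probability at least $(1-1/\sigma)^{\sigma-2}\ge1/3$. By~\eqref{eq:free} there are at most $3c\sigma|X|$ such pairs, and so
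\begin{equation}\label{eq:gamma}
\sum_{u\in X}|\Gamma(u)|\le7c\sigma|X| .
\end{equation}

\paragraph{One round.}
Let $X\subseteq U$ be the set of elements not yet handled; initially $X=U$. A round finds a subset $Y\subseteq X$ and gives each $i$ at most one list, which lies in $Y$ and contains $Z_i\cap Y$.

\begin{enumerate}
\item \emph{Filtering.} Sample $Q\subseteq X$ at rate $1/(70c\sigma)$. With a backward probe and then a forward probe, find all $u\in X$ with $\Gamma(u)\cap Q\ne\varnothing$. Let $X_0$ be the rest of $X$. By~\eqref{eq:gamma}, $\mathbb E|X\setminus X_0|\le|X|/10$. With high probability, every $u\in X_0$ has $|\Gamma(u)|=O(\sigma\log b)$.

\item \emph{Choosing anchors.} Let $J=\lceil\log_2b\rceil$. For $j<J$, obtain $X_{j+1}$ by keeping each element of $X_j$ with probability $1/2$. For each $i$ with $Z_i\cap X_0\ne\varnothing$, take the largest $j$ with $Z_i\cap X_j\neq\varnothing$, and let $a(i)$ be an element of this intersection. This takes $J+1$ backward probes. The \emph{anchors} of $u\in X_0$ are the elements $a(i)$ with $u\in Z_i$.

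We count the pairs $(u,w)$ in which $w$ is an anchor of $u$. At most $|X|$ have $u=w$. Those from level $J$ number at most $|X|$ in expectation, because $\mathbb E|X_J|\le1$. A pair with $u\ne w$ from level $j<J$ is free with respect to $X_{j+1}$ and has $w\in X_j$. These two events are independent. By~\eqref{eq:free}, applied to $X_0$, the expected number of such pairs is at most $2\cdot2^{-j}\cdot c|X|\,2^{j+1}=4c|X|$.

The expected total is thus at most $(4cJ+2)|X|$. Put $k=\lceil10(4cJ+2)\rceil$. In expectation, at most $|X|/10$ elements have more than $k$ anchors.

\item \emph{Recovering anchors.} Color $X_0$ randomly with $10k^2$ colors. For each color, bit position and bit value, make a forward probe with those $i$ for which $a(i)$ has that color and has that bit value at that position of its index.

Fix $u\in X_0$ and a color. If $u$ has no anchor of this color, none of these probes reports $u$. If it has exactly one, the probes spell out its index. If it has several, then at some position both bit values report $u$. So we can identify the set $Y$ of elements of $X_0$ whose anchors have distinct colors, and list all their anchors. An element with at most $k$ anchors fails to be in $Y$ with probability at most $1/20$.

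\item \emph{Forming lists.} For each $w\in X_0$, let $L_w$ list the elements of $Y$ that have $w$ as an anchor. Give $i$ a pointer to $L_{a(i)}$ if $a(i)$ is defined; otherwise $Z_i\cap Y$ is empty. By construction $Z_i\cap Y\subseteq L_{a(i)}$. Also $L_w\subseteq\Gamma(w)$, so with high probability each list has length $O(\sigma\log b)$.
\end{enumerate}

\paragraph{Conclusion.}
A round uses $O(\log^3b)$ probes and $\OO(b)$ further time, and
\[
\mathbb E|X\setminus Y|\le\Big(\frac1{10}+\frac1{10}+\frac1{20}\Big)|X|=\frac{|X|}{4}.
\]
We replace $X$ by $X\setminus Y$ and run $\Theta(\log b)$ rounds in all. What remains of $X$ then becomes one last list, shared by all terminals. With high probability this list is empty. The lists of each $i$ are always disjoint and cover $Z_i$, and with high probability their total length is $O(\sigma\log^2b)=\OO(\ell)$. Together with~\eqref{eq:size}, this proves Lemma~\ref{lem:lists}.\qed

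\end{document}
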